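\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbH}{{\mathbb H}}
\newcommand{\Oh}{{\mathcal O}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sQ}{{\mathcal Q}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\Schur}{{\mathbb S}}
\newcommand{\tensor}{\otimes}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\wid}{width}
\DeclareMathOperator{\len}{length}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{conj}{Conjecture}
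\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{corc}{Corollary C}

\begin{document}

\title[The generic Buchweitz--Greuel--Schreyer conjecture]{The generic
Buchweitz--Greuel--Schreyer conjecture for semistable bundles in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ravindra and Tripathi have conjectured that an arithmetically Cohen-Macaulay
(ACM) bundle of rank less than $2^{\lfloor (n+1)/2\rfloor}$ on a general
hypersurface of dimension $n$ and high degree $d$ is a sum of line bundles. We
prove this for semistable bundles and for simple bundles, for all large $n$ and
all $d\geq n^2$. In fact such bundles split up to rank $2^{n-o(n)}$, roughly the
square of the conjectured bound. More generally, the conjecture holds in this
range whenever the Harder--Narasimhan slopes differ by at most
$\epsilon nd/\log n$. As an application, a codimension two ACM subscheme defined
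by $2^{n-o(n)}$ equations of degree $O(d)$ is cut out by a codimension two
subscheme of projective space.
\end{abstract}
\maketitle

\section{Introduction}
All varieties are defined over $\bbC$.

The Noether--Lefschetz theorem says that every line bundle on a very general
surface of degree at least four in $\bbP^3$ comes from $\bbP^3$. Looking for an
analogue in codimension two, Griffiths and Harris \cite{GH} asked whether every
curve on a general hypersurface $X\subset\bbP^4$ of degree at least six is the
intersection of $X$ with a surface. Voisin \cite{V} showed that the answer is no.
Mohan Kumar, Rao and Ravindra \cite{MPR3} traced the failure, in every
dimension, to the existence of certain vector bundles.

Let $X\subset\bbP^{n+1}$ be a smooth hypersurface of dimension $n\geq3$. A bundle
$E$ on $X$ is {\it arithmetically Cohen-Macaulay} (ACM) if $\HH^i(X,E(t))=0$ for
all $t$ and all $0<i<n$. It is {\it split} if it is a sum of line bundles. A
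subscheme of $X$ is ACM if its homogeneous coordinate ring is Cohen-Macaulay.
Non-split ACM bundles exist as soon as $\deg X>1$, and they give codimension two
ACM subschemes which do not extend to $\bbP^{n+1}$. A Noether--Lefschetz theorem
in higher rank must therefore come with a bound on the rank. The expected bounds
are the following.

\begin{conj}[Buchweitz--Greuel--Schreyer \cite{BGS}]\label{bgs}
On a smooth hypersurface of dimension $n$, every ACM bundle of rank less than
$2^{\lfloor (n-1)/2\rfloor}$ is split.
\end{conj}

\begin{conj}[Ravindra--Tripathi \cite{RT1,RT2}]\label{gbgs}
On a general hypersurface of dimension $n$ and sufficiently high degree, every
ACM bundle of rank less than $2^{\lfloor (n+1)/2\rfloor}$ is split.
\end{conj}

Most of what is known concerns ranks two and three.

\begin{thm}\label{known}
Let $X\subset\bbP^{n+1}$ be a smooth hypersurface of degree $d$. An ACM bundle of
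rank $r$ on $X$ is split in each of the following cases.
\begin{enumerate}
\item $r\leq3$ and $n\geq5$ {\rm(\cite{Kl,T})}.
\item $r\leq3$, $n=4$, $d\geq3$ and $X$ is general {\rm(\cite{MPR1,RT2})}.
\item $r=2$, $n=3$, $d\geq6$ and $X$ is general {\rm(\cite{MPR2})}.
\end{enumerate}
\end{thm}

Biswas and Ravindra \cite{BR} carried the rank two theory over to general
complete intersections of high multidegree, using infinitesimal invariants of
normal functions. Lopez, Ravindra and Raychaudhury \cite{LRR} have recently
applied that method in arbitrary rank, to globally generated bundles which are
$(d-c_1-1)$-regular. Erman \cite{Er} proved the algebraic form of Conjecture
\ref{bgs} for polynomials which are generic among those of a given strength.
Brown and Walker \cite{BW} related it to lower bounds for sheaf cohomology. For
Ulrich bundles, which form a special class of semistable ACM bundles, the bound
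$r\geq\sqrt{n+2}-1$ of \cite{BES} was improved to roughly $r\geq n$ by Lopez,
Raychaudhury and Takahashi \cite{LRT}.

Here we reach the bound of Conjecture \ref{gbgs}, and go well past it, for a
class of ACM bundles which contains all the semistable ones.

\section{Main results}
An ACM bundle $E$ on $X$ has a minimal resolution
\begin{equation}\label{res}
0\to\bigoplus_j\Oh_{\bbP^{n+1}}(-b_j)\to\bigoplus_i\Oh_{\bbP^{n+1}}(-a_i)\to E\to0.
\end{equation}
We call $\wid(E):=\max b_j-\min a_i$ the {\it width} of $E$. It is unchanged by
twisting.

\begin{thma}
There is an absolute constant $C$ with the following property. Let
$X\subset\bbP^{n+1}$ be a general hypersurface of dimension $n\geq3$ and degree
$d\geq n^2$, and let $w\geq1$ be an integer. If $E$ is a non-split ACM bundle on
$X$ of width at most $wd$, then
$$\rank E\ \geq\ 2^{\,n-C\sqrt{wn\log n}}.$$
\end{thma}

Slopes are normalised by $\mu(\Oh_X(1))=1$, and semistable means slope
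semistable. A bundle is {\it simple} if its only endomorphisms are scalars. Both
kinds of bundle have width at most $d$ (Lemma \ref{width}), and this leads to the
next result.

\begin{thmb}
There are absolute constants $n_0$ and $\epsilon>0$ such that the following holds
on a general hypersurface $X$ of dimension $n\geq n_0$ and degree $d\geq n^2$.
\begin{enumerate}
\item A semistable or simple ACM bundle of rank less than
$2^{\,n-C\sqrt{n\log n}}$ is split. In particular, Conjecture \ref{gbgs} holds
for such bundles.
\item More generally, Conjecture \ref{gbgs} holds for all ACM bundles $E$ with
$$\mu_{\max}(E)-\mu_{\min}(E)\leq\epsilon\,nd/\log n.$$
\end{enumerate}
\end{thmb}

It is essential that $X$ be general. On a Fermat hypersurface of even degree, the
pull-back of a spinor bundle from the quadric is a non-split ACM bundle of width
$d/2$ and rank $2^{\lfloor (n-1)/2\rfloor}$. So the exponent doubles when one
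passes from this example to a general hypersurface.

We do not prove Conjecture \ref{gbgs} in full. Small dimensions are left open,
and so are the very unstable bundles. For instance, the bundle of rank $2^{n-1}$
given by the Koszul complex of a point of $X$ has width about $nd/2$, and Theorem
A says nothing about bundles as wide as this.

Theorem A also gives a positive answer to the question of Griffiths and Harris
in a large range, with no stability hypothesis.

\begin{corc}
Let $X$ and $w$ be as in Theorem A, and let $Z\subset X$ be an ACM subscheme of
codimension two. Suppose that the ideal of $Z$ in $X$ is generated by at most
$2^{\,n-C\sqrt{3wn\log n}}$ forms of degree at most $wd$. Then $Z=X\cap Y$ for an
ACM subscheme $Y\subset\bbP^{n+1}$ of codimension two.
\end{corc}

The proof estimates one cohomology group in two ways. Since $X$ is general, every
form of degree $d$ acts null-homotopically on the matrix factorisation of $E$.
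This use of genericity goes back to \cite{MPR1}. The homotopies give many classes
in the cohomology of the endomorphism complex twisted by an auxiliary homogeneous
bundle (Proposition \ref{lower}). Bott's theorem bounds the same group in terms
of the endomorphism complex on a small linear section (Proposition \ref{upper}).
That complex is in turn controlled by the rank of $E$ (Proposition \ref{length}).

Pairing a free complex with homogeneous bundles whose cohomology has prescribed
zeros is the method of Eisenbud and Schreyer \cite{ES}. It was developed for
complexes with homology in \cite{EE} and for differential modules in \cite{Ba}.
Our auxiliary bundle is a thickened version of their bundles.

\section{The endomorphism complex of an ACM bundle}\label{complex}
Put $N=n+2$, $S=\bbC[x_1,\dots,x_N]$ and $\bbP=\bbP^{N-1}$. We write $\fm$ for
the irrelevant ideal of a polynomial ring. Let $X=\{f=0\}$ be smooth of degree
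$d$, and put $\delta=d/2$. Let $E$ be an ACM bundle of rank $r$ and let
$M=\bigoplus_t\HH^0(X,E(t))$. The sequence \eqref{res} comes from a minimal
resolution
$$0\to F_1\xrightarrow{\ \varphi\ }F_0\to M\to0.$$
Up to a scalar, $\det\varphi=f^r$. Hence $F_0$ and $F_1$ have rank at most $rd$.
As $\varphi$ has no zero row or column, all their generators have degrees in
$[\min a_i,\max b_j]$.

\begin{lemma}\label{width}
We have $\wid(E)\leq d+\mu_{\max}(E)-\mu_{\min}(E)$. If $E$ is simple, then
$\wid(E)\leq d$.
\end{lemma}

\begin{proof}
The dual of \eqref{res} is a minimal resolution of $E^\vee(d)$. So both
$E(\min a_i)$ and $E^\vee(d-\max b_j)$ have non-zero sections. Their product is a
non-zero map $E\to E(d-\wid(E))$, and both assertions follow.
\end{proof}

From now on $E$ has no line bundle summand. By \cite{Ei}, there is a map
$\psi:F_0(-d)\to F_1$ with entries in $\fm$ such that $\varphi\psi$ and
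$\psi\varphi$ are multiplication by $f$. Define $F_j$ for all $j$ by
$F_{j+2}=F_j(-d)$, and let $D:F_j\to F_{j-1}$ be alternately $\varphi$ and
$\psi$. The $2$-periodic endomorphisms of $F_\bullet$ form a differential graded
$S$-algebra $A$, with
$$A^i=\Hom(F_i,F_0)\oplus\Hom(F_{i+1},F_1),\qquad
\partial\alpha=D\alpha-(-1)^i\alpha D.$$
Each $A^i$ is a graded free $S$-module with a basis of matrix units. The
differential preserves degrees, $\partial A\subset\fm A$, and $A^{i+2}=A^i(d)$.

Suppose that $\wid(E)\leq wd$, and put $k=2w+1$. The basis elements of the two
summands of $A^{-p}$ have degrees within $wd$ of $\lceil p/2\rceil d$ and
$\lfloor p/2\rfloor d$ respectively. Therefore
\begin{equation}\label{degrees}
\text{the basis elements of $A^{-p}$ have degrees in }
[(p-k)\delta,\ (p+k)\delta].
\end{equation}
For a real number $b$, let $G_bA\subset A$ be the $S$-span of the basis elements
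of degree at most $b$. It is a subcomplex, and
$G_bA\cdot G_{b'}A\subset G_{b+b'}A$.

The next lemma is the only place where we need $X$ to be general.

\begin{lemma}\label{general}
There is a dense open set of $f\in S_d$ such that, for every $E$ as above with
$r\leq2^n$ and $\wid(E)\leq nd$, we have $S_d\cdot1\subset\partial A^{-1}$.
\end{lemma}

\begin{proof}
Up to a twist there are finitely many possibilities for $(F_0,F_1)$. For each of
them consider the variety of triples $(\varphi,\psi,f)$ with
$\varphi\psi=f$ and $\psi\varphi=f$, and stratify it by smooth subvarieties. By
generic smoothness, there is a dense open subset of $S_d$ over which every
stratum is smooth. For $f$ in this subset and any $g\in S_d$, there is then a
tangent vector $(\dot\varphi,\dot\psi,g)$ at $(\varphi,\psi,f)$. The equations
$\dot\varphi\psi+\varphi\dot\psi=g$ and $\dot\psi\varphi+\psi\dot\varphi=g$ say
that $\partial(\dot\varphi,\dot\psi)=g\cdot1$.
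\end{proof}

We shall twice use the following form of the uniqueness of Harder--Narasimhan
filtrations.

\begin{lemma}\label{submodular}
Let $V$ be a finite dimensional irreducible representation of a group. Let $\rho$
be an invariant integer valued function on the subspaces of $V$, with $\rho\geq0$,
$\rho(0)=0$ and
$$\rho(W+W')+\rho(W\cap W')\leq\rho(W)+\rho(W').$$
Then $\rho(W)\geq\rho(V)\dim W/\dim V$ for every $W$.
\end{lemma}

\begin{proof}
The function $\rho(W)-\rho(V)\dim W/\dim V$ attains its minimum and satisfies the
displayed inequality. So a sum of two minimisers is a minimiser. The largest
minimiser is invariant, hence is $0$ or $V$, and the minimum is zero.
\end{proof}

\section{ACM bundles of bounded width on a general hypersurface}\label{core}

\noindent{\bf Notation:} Throughout this section $d\geq n^2$, the form $f$ is as
in Lemma \ref{general}, and $E$ is a non-zero ACM bundle without line bundle
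summands, of rank $r\leq2^n$ and width at most $wd$. We assume that
$1\leq w\leq c_0n/\log n$, where $c_0$ is a sufficiently small absolute constant.
In particular $n$ is large. Put
$$q=\Big\lceil\sqrt{wn/\log n}\,\Big\rceil,\qquad
b=\Big(1-\frac{k+1}{q}\Big)\delta,\qquad \nu=\lceil d-b\rceil.$$
Then $2(k+1)\leq q\leq n/100$ and $\nu\leq d$. We write $x\lesssim y$ if
$$x\leq e^{C'\sqrt{wn\log n}}\,y$$
for an absolute constant $C'$. Thus factors $N^{O(q)}$ and $e^{O(wn/q)}$ may be
ignored, but powers of $d$ may not. Finally, let
$$\fa=\{g\in S_d:\ g\cdot1\in\partial(G_bA^{-1})\},\qquad
\theta=\frac{\dim S_d/\fa}{\dim S_d}.$$
The number $\theta$ can be very small when $d$ is large. It will appear in both
of our estimates and cancel.

\subsection{Restriction to a linear section}
Let $S\to T=\bbC[x_1,\dots,x_q]$ be the restriction to a general linear subspace
$\bbP^{q-1}\subset\bbP$, in suitable coordinates. Put $A_T=A\tensor_ST$ and
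$$J=\{g\in T:\ g\cdot1\in\partial A_T^{-1}\}.$$
Elements of the ideal $J$ act null-homotopically on $A_T$. We have
$\fm^d\subset J$ by Lemma \ref{general}, and $1\notin J$ because
$\partial A\subset\fm A$. So
$$\eta:=\dim\HH^0(A_T)+\dim\HH^1(A_T)$$
is finite. The aim of this subsection is the following bound.

\begin{prop}\label{length}
We have $\theta>0$ and $\eta\lesssim r^2\theta d^q$.
\end{prop}

Let $\fb\subset T$ be the saturation of $\fa T$, and let $\Theta=\dim(T/\fb)_d$.
Apply Lemma \ref{submodular} to the $\GL_N$-module $S_d$, with $\rho(W)$ the
dimension of the restriction of $W$ to a general $\bbP^{q-1}$. This gives
\begin{equation}\label{green}
\Theta\leq\theta\dim T_d.
\end{equation}
(Compare Green's hyperplane restriction theorem \cite{Gr}.)

\begin{lemma}\label{product}
If $g\in\fb$, then $g^q\in J$. In particular $\fb\neq T$, and so $\Theta\geq1$.
\end{lemma}

\begin{proof}
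Choose $s\geq1$ with $x_i^sg\in\fa T$ for all $i$. Write
$x_i^sg\cdot1=\partial h_i$ with $h_i\in G_bA_T^{-1}$. We claim that, for
$0\leq j\leq q$,
$$g^{q-j}h_1\cdots h_j\in\partial A_T+(x_1^s,\dots,x_j^s)A_T.$$
For $j=q$ the product lies in $G_{qb}A_T^{-q}$. This module is zero by
\eqref{degrees}, since $qb<(q-k)\delta$.

Assume the claim for some $j\geq1$, and work modulo $(x_1^s,\dots,x_{j-1}^s)$.
There $g^{q-j}h_1\cdots h_j=\partial\alpha+x_j^s\beta$. Applying $\partial$ gives
$$\pm x_j^s\,g^{q-j+1}h_1\cdots h_{j-1}=x_j^s\,\partial\beta.$$
As $x_j^s$ is a non-zero divisor, the claim holds for $j-1$. The case $j=0$ is
the lemma.
\end{proof}

We now localise at $\fm$, and write $e(\fc;R)$ for the multiplicity of an
$\fm$-primary ideal $\fc$ on a quotient $R$ of $T$. We need two classical facts.

\begin{thm}\label{lechrees}
Let $\fc$ be an ideal of finite colength in a regular local ring $R$ of dimension
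$q$.
\begin{enumerate}
\item {\rm(Lech \cite{Le})} $e(\fc;R)\leq q!\,\len(R/\fc)$.
\item {\rm(Rees \cite{Re})} There are integers $m_v\geq0$, indexed by the Rees
valuations $v$ of $\fc$, such that $e(\fc;R/x)=\sum_vm_v\,v(x)$ for every
non-zero $x$ in the maximal ideal.
\end{enumerate}
\end{thm}

Recall that the Rees valuations are the orders of vanishing along the exceptional
prime divisors of the normalised blow-up of $\fc$.

\begin{lemma}\label{multiplicity}
The ideal $\fc=\fb+\fm^d$ satisfies $e(\fc;T/f)\leq2q\cdot q!\,d\,\Theta$.
\end{lemma}

\begin{proof}
Let $x$ be a linear form which is a non-zero divisor on $T/\fb$. Then
$\len T/\fc\leq d\Theta$ and $\len T/(\fc,x)\leq\Theta$. By Lech's inequality,
\begin{equation}\label{lech}
e(\fc;T)\leq q!\,d\,\Theta,\qquad e(\fc;T/x)\leq(q-1)!\,\Theta.
\end{equation}

Let $v$ be a Rees valuation of $\fc$. We claim that
\begin{equation}\label{valuation}
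v(f)\leq q\,v(\fc)+d\,v(\fm).
\end{equation}
Let $a-1$ be the order of $dx_1\wedge\dots\wedge dx_q$ along the divisor of $v$.
Let $g_1,\dots,g_q$ generate a reduction of $\fc$. The divisor of $v$ is mapped
onto $\bbP^{q-1}$ by $(g_1:\dots:g_q)$. So $v(g_i)=v(\fc)$ for all $i$, and the
residues of the $g_i/g_1$, $i>1$, are algebraically independent. Hence
$\bigwedge_idg_i/g_i$ has a pole of order exactly one along this divisor. Since
$\bigwedge_idg_i$ is a multiple of $\bigwedge_idx_i$ by an element of $T_\fm$, we
get $a\leq q\,v(\fc)$.

The hypersurface $X\cap\bbP^{q-1}$ is smooth, so the partial derivatives of $f$
generate a reduction of $\fm^{d-1}$. Choose $i$ with
$v(\partial f/\partial x_i)=(d-1)v(\fm)$. The logarithmic form
$df/f\wedge\bigwedge_{j\neq i}dx_j/x_j$ has at most a simple pole. This gives
$v(f)\leq a+(d-1)v(\fm)$, and \eqref{valuation} follows.

By Rees' formula, $\sum m_vv(\fc)=e(\fc;T/g_1)=e(\fc;T)$ and
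$\sum m_vv(\fm)\leq e(\fc;T/x)$. So \eqref{valuation} gives
$$e(\fc;T/f)\leq q\,e(\fc;T)+d\,e(\fc;T/x),$$
and we conclude by \eqref{lech}.
\end{proof}

\begin{lemma}\label{rank}
We have $\eta\leq r^2e(J;T/f)$.
\end{lemma}

\begin{proof}
Choose $g_1,\dots,g_{q-1}\in J$ generating a reduction of $J$ modulo $f$. Put
$T'=T_\fm/(g_1,\dots,g_{q-2})$ and $M'=M\tensor_ST'$. The complex $A\tensor T'$ is
quasi-isomorphic to the tensor product of $A\tensor T_\fm$ with the Koszul complex
on $g_1,\dots,g_{q-2}$. These elements act null-homotopically, so this tensor
product is a sum of shifts of $A\tensor T_\fm$. In particular,
$\eta\leq\len\HH^0(A\tensor T')$.

The element $f$ is a non-zero divisor on $T'$, so $\varphi\tensor T'$ is
injective. Thus every endomorphism of $M'$ lifts to a cycle of $A^0\tensor T'$,
and the lift is unique up to a boundary. It follows that $\HH^0(A\tensor T')$ is
a quotient of $\End(M')/g_{q-1}\End(M')$.

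The ring $T'/f$ is Cohen-Macaulay of dimension one. The module $\End(M')$ has
positive depth, and it is free of rank $r^2$ at the minimal primes. So the last
quotient has length $r^2\len T'/(f,g_{q-1})=r^2e(J;T/f)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{length}]
By Lemma \ref{product} and \eqref{green}, $\theta>0$. The ideal $J$ contains the
$q$-th powers of a set of generators of $\fc$, and these generate a reduction of
$\fc^q$. Hence $e(J;T/f)\leq q^{q-1}e(\fc;T/f)$. Now combine Lemmas
\ref{multiplicity} and \ref{rank} with \eqref{green}.
\end{proof}

We also need to know where the cohomology of $A_T$ lies.

\begin{lemma}\label{range}
If $\HH^{-p}(A_T)_e\neq0$, then $(p-k)\delta\leq e\leq(p+q+k)\delta$.
\end{lemma}

\begin{proof}
The lower bound follows from \eqref{degrees}. Since $A_T$ is exact away from
$\fm$, tensoring with the \v{C}ech complex gives
$\HH^{-p}(A_T)\cong\HH^{-p-q}(A_T\tensor\HH^q_\fm(T))$. The module $\HH^q_\fm(T)$
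lives in negative degrees, so \eqref{degrees} gives the upper bound too.
\end{proof}

\subsection{An auxiliary bundle}
Let $Q$ be the tautological quotient bundle, of rank $s$, on $\bbP^s$. For a
partition $\lambda=(\lambda_1\geq\dots\geq\lambda_s\geq0)$, call
$$z_i=\lambda_{s+1-i}+i\qquad(1\leq i\leq s)$$
the {\it roots} of the Schur bundle $\Schur_\lambda Q$. Every strictly increasing
sequence of positive integers occurs. The following is Bott's theorem together
with the branching rule (see \cite{We} and \cite[\S6]{ES}).

\begin{thm}\label{bott}
\begin{enumerate}
\item The bundle $\Schur_\lambda Q(-x)$ has cohomology only in degree
$\#\{i:z_i<x\}$, and there it has dimension
$$\frac{\rank\Schur_\lambda Q}{s!}\prod_{i=1}^s|z_i-x|.$$
\item The restriction of $\Schur_\lambda Q$ to a linear subspace of codimension
$q$ is a sum of Schur bundles whose roots $z_i'$ satisfy
$z_i\leq z_i'\leq z_{i+q}-q$.
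\end{enumerate}
\end{thm}

Put $l=3q$, $c=N-1-l$ and $m=\lfloor c/2\rfloor$. Let $\lambda$ be the partition
whose roots on $\bbP$ are $1,\dots,l$, followed by
$$\lceil(j+2)\delta\rceil\quad(1\leq j\leq m),\qquad
\lceil(j+6q+2)\delta\rceil\quad(m<j\leq c).$$
It has $c$ non-zero parts, each at least $d$.

Let $\Gr$ be the Grassmannian of $l$-planes in $\bbP$, and let $\sQ$ be its
tautological quotient bundle, of rank $c$. The incidence variety
$\Sigma\subset\bbP\times\Gr$ is the zero locus of a regular section of
$\Oh(1)\boxtimes\sQ$. Let $\Sigma_\nu$ be defined by the $\nu$-th power of its
ideal. We set
$$\sU=\mathrm{pr}_{1*}(\Oh_{\Sigma_\nu}\tensor\Schur_\lambda\sQ),\qquad
V=\HH^0(\Gr,\Schur_\lambda\sQ),\qquad B=\binom{\nu+c-1}{c}.$$
The sheaf $\sU$ and the natural map $V\tensor\Oh_\bbP\to\sU$ are
$\GL_N$-equivariant.

\begin{lemma}\label{aux}
\begin{enumerate}
\item The map $S_t\tensor V\to\HH^0(\sU(t))$ is bijective for all $t<\nu$.
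\item $\sU$ is a vector bundle. It has a filtration with quotients
$\sU_\alpha(-\mu_\alpha)$, where $0\leq\mu_\alpha<\nu$ and the $\sU_\alpha$ are
Schur bundles with
$$\sum_\alpha h^0(\sU_\alpha)\leq B\dim V.$$
\item The roots of each $\sU_\alpha$ satisfy $z_i=i$ for $i\leq l$, and
\begin{align*}
j\delta&\leq z_{l+j}<(j+3)\delta&&(1\leq j\leq m),\\
(j+6q)\delta&\leq z_{l+j}<(j+6q+3)\delta&&(m<j\leq c).
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
If $I$ is the ideal of an $l$-plane, then $S/I^\nu$ is Cohen-Macaulay of
dimension $l+1\geq2$. So $\mathrm{pr}_{2*}\Oh_{\Sigma_\nu}(t)$ is the bundle with
fibres $(S/I^\nu)_t$. For $t<\nu$ this is $S_t\tensor\Oh_{\Gr}$, which proves (1).

The sheaf $\Oh_{\Sigma_\nu}$ is filtered by the sheaves
$\Oh_\Sigma(-\mu)\tensor\Sym^\mu\sQ^\vee$ with $0\leq\mu<\nu$. By Pieri's rule,
$\Schur_\lambda\sQ\tensor\Sym^\mu\sQ^\vee$ is a sum of bundles
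$\Schur_{\lambda'}\sQ$ with $\lambda_i-\mu\leq\lambda_i'\leq\lambda_i$ for
$i\leq c$. Since $\mu<d$, each $\lambda'$ is a partition, and its roots are as in
(3). Now $\Sigma\to\bbP$ is the Grassmann bundle of rank $c$ quotients of $Q$. By
the Borel--Weil--Bott theorem, $\Schur_{\lambda'}\sQ$ has direct image
$\Schur_{\lambda'}Q$ and no higher direct images. This gives the filtration.

Finally, $\Sym^\mu\sQ$ is globally generated, so its dual is a subsheaf of a
trivial bundle of the same rank. Therefore
$$\sum_\alpha h^0(\sU_\alpha)
=\sum_{\mu<\nu}h^0(\Gr,\Schur_\lambda\sQ\tensor\Sym^\mu\sQ^\vee)
\leq\sum_{\mu<\nu}\binom{\mu+c-1}{c-1}\dim V=B\dim V.\qedhere$$
\end{proof}

We have $\nu+c\leq\delta\big(1+(k+1)/q+N/\delta\big)$ and
$\dim S_d\geq d^{l+c}/(l+c)!$. Since $d\geq n^2$, it follows that
\begin{equation}\label{half}
\frac{B\,d^l}{\dim S_d}\leq N^l\Big(\frac{\nu+c}{d}\Big)^c\lesssim2^{-n}.
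\end{equation}

Let $\sA$ be the complex of vector bundles on $\bbP$ associated with $A(d)$. It
is exact by Lemma \ref{general}. The group we shall estimate is
$$\mathsf H:=\HH^{-1}\big(\HH^0(\bbP,\sA^\bullet\tensor\sU)\big).$$

\subsection{The lower bound}
\begin{prop}\label{lower}
We have $\dim\mathsf H\geq\frac12\,\theta\dim S_d\dim V$.
\end{prop}

\begin{proof}
Let $K$ be the kernel of $S_d\tensor V\to\HH^0(\sU(d))$. By Theorem \ref{bott} and
Lemma \ref{aux},
$$h^0(\sU(d))\leq B\dim V\prod_{i=1}^l\Big(1+\frac di\Big)
\prod_{j=1}^c\Big(1+\frac2j\Big)\lesssim B\,d^l\dim V.$$
By \eqref{half} and the smallness of $c_0$, we get
$\dim K\geq\frac12\dim S_d\dim V$.

Choose a linear map $\sigma:S_d\to(A^{-1})_d$ with $\partial\sigma(g)=g\cdot1$.
For $\kappa\in K$, the image of $(\sigma\tensor1)\kappa$ in
$\HH^0(\sA^{-1}\tensor\sU)$ is a cycle. This defines a linear map
$K\to\mathsf H$. We claim that its kernel lies in $\fa\tensor V$.

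Write $A=G_bA\oplus A'$ as modules, where $A'$ is spanned by the basis elements
of degree greater than $b$. Let $\sA'$ be the summand of $\sA$ corresponding to
$A'$. It is a sum of line bundles $\Oh(t)$ with $t<\nu$. So by Lemma
\ref{aux}(1),
\begin{equation}\label{iso}
A'_d\tensor V\cong\HH^0(\sA'\tensor\sU).
\end{equation}
Suppose that the cycle attached to $\kappa$ is $\partial\xi$. By \eqref{iso}, the
$\sA'$-component of $\xi$ comes from an element $\xi'\in A'_d\tensor V$. Put
$h=(\sigma\tensor1)\kappa-\partial\xi'$. Its image is $\partial(\xi-\xi')$, which
has no $\sA'$-component because $G_bA$ is a subcomplex. By \eqref{iso} again,
$h\in G_bA^{-1}\tensor V$. Since $\partial h=\kappa\cdot1$, we have
$\kappa\in\fa\tensor V$, as claimed.

Thus $\dim\mathsf H$ is at least the rank of $K\to(S_d/\fa)\tensor V$. For
$W\subset S_d^\vee$, let $\rho(W)$ be the dimension of the image of
$W\tensor V^\vee$ in $K^\vee$. The rank in question is $\rho(\fa^\perp)$. As $K$
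is $\GL_N$-invariant, Lemma \ref{submodular} applies, and it gives
$\rho(\fa^\perp)\geq\theta\dim K$.
\end{proof}

\subsection{The upper bound}
The gap in the middle of the roots was chosen with the next lemma in mind.

\begin{lemma}\label{middle}
Let $L\subset\bbP$ be a linear subspace of codimension $q$. Let $p\geq4$, and let
$x$ be an integer with $(p-q)\delta\leq x\leq(p+2q)\delta$. Then
$\HH^{p-2}(L,\sU_\alpha(-x)|_L)=0$ unless $m+2q+2\leq p\leq m+3q+2$. In all cases
$$h^{p-2}(L,\sU_\alpha(-x)|_L)\lesssim2^{-n}d^{\,l-q}\,h^0(\sU_\alpha).$$
\end{lemma}

\begin{proof}
Let $z_i$ be the roots of $\sU_\alpha$, and put $t=\#\{i:z_i<x\}$. Suppose that a
summand of $\sU_\alpha|_L$, with roots $z_i'$, contributes. By Theorem
\ref{bott},
$$t-q\leq p-2\leq t.$$
Also $z_i'=i$ for $i\leq l-q$, so no twist of this summand has cohomology in
degrees strictly between $0$ and $l-q$. Hence $p-2\geq2q$, and so $x>l$. Lemma
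\ref{aux}(3) now gives
$$3q+\min(m,\,p-q-3)\leq t\leq3q+\max(m,\,p-4q).$$
Since $q>2$, the two displays are compatible only if the minimum and the maximum
are both $m$. This gives the stated range for $p$.

In that range $|x-m\delta|\leq6q\delta$. We have $|z_i-i\delta|\leq4q\delta$ for
all $i$, and so $|z_i'-i\delta|\leq5q\delta$. Therefore
$$\prod_{i=1}^{N-1-q}|z_i'-x|\leq\delta^{N-1-q}\prod_{i=1}^{N-1-q}(|i-m|+11q)
\lesssim\delta^{\,l+c-q}\,m!\,(c-m)!.$$
On the other hand $\prod_iz_i\geq\delta^cc!$. The ranks of the summands add up to
the rank of $\sU_\alpha$. So Theorem \ref{bott}(1) gives
$$\frac{h^{p-2}(L,\sU_\alpha(-x)|_L)}{h^0(\sU_\alpha)}
\lesssim\frac{(N-1)!}{(N-1-q)!}\ \delta^{\,l-q}\binom cm^{-1}
\lesssim2^{-n}d^{\,l-q}.\qedhere$$
\end{proof}

\begin{prop}\label{upper}
We have $\dim\mathsf H\lesssim2^{-n}d^{\,l-q}\,\eta\,B\dim V$.
\end{prop}

\begin{proof}
Let $\mathcal Z=\ker(\sA^{-2}\to\sA^{-1})$. Let $\sT$ be the complex
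$\sA^{-N-4}\to\dots\to\sA^{-3}$, with its terms in their original degrees. Since
$\sA$ is exact and $\dim\bbP=N-1$, we have
$$\mathsf H\hookrightarrow\HH^1(\mathcal Z\tensor\sU)\cong\bbH^{-2}(\sT\tensor\sU).$$

For a linear substitution $\gamma$ of the variables, not necessarily invertible,
let $\sT_\gamma$ be the complex obtained by applying $\gamma$ to the entries of
the differentials of $\sT$. The dimension of $\bbH^{-2}(\sT_\gamma\tensor\sU)$ is
upper semicontinuous in $\gamma$. It is constant on $\GL_N$, because $\sU$ is
homogeneous. So we may replace $\sT$ by $\sT_\gamma$, where $\gamma$ is the
composite $S\to T\hookrightarrow S$. This complex comes from a truncation of
$A_T\tensor_TS(d)$, and $S$ is flat over $T$. We bound its hypercohomology by
$$\sum_{p=3}^{N+4}h^{p-2}\big(\mathcal H^{-p}(\sT_\gamma)\tensor\sU\big).$$

The term $p=N+4$ vanishes for dimension reasons. The sheaf
$\mathcal H^{-3}(\sT_\gamma)$ comes from a graded $T$-module, so it has a
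resolution of length at most $q$ by sums of line bundles. No twist of $\sU$ has
cohomology in degrees $1,\dots,l-1$, and $q+1<l$. So the term $p=3$ vanishes too.

For $3<p<N+4$, the sheaf $\mathcal H^{-p}(\sT_\gamma)$ comes from the finite
length module $\HH^{-p}(A_T)$. It is therefore filtered by at most $\eta$ sheaves
$\Oh_L(d-e)$, where $L=\{x_1=\dots=x_q=0\}$ and $e$ is as in Lemma \ref{range}.
Filtering $\sU$ as well, we are left with the sheaves $\sU_\alpha(-x)|_L$, where
$$x=e+\mu_\alpha-d\in[(p-k-2)\delta,\ (p+q+k)\delta].$$
Since $k+2\leq q$, Lemma \ref{middle} applies. Only $q+1$ values of $p$
contribute. Summing over $\alpha$ with Lemma \ref{aux}(2) gives the result.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem A]
Let $X$ be smooth and as in Lemma \ref{general}. Discarding the line bundle
summands of $E$ increases neither its rank nor its width, so we may assume that
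there are none. We may also assume that $r=\rank E\leq2^n$. If
$w>c_0n/\log n$, the asserted bound is at most $1$ once $C\geq c_0^{-1/2}$. So we
may assume that we are in the situation of Section \ref{core}.

Propositions \ref{lower}, \ref{upper} and \ref{length} give
$$\theta\dim S_d\ \lesssim\ 2^{-n}d^{\,l-q}\,\eta\,B\
\lesssim\ 2^{-n}r^2\,\theta\,B\,d^l.$$
Since $\theta>0$, we may cancel it. By \eqref{half} we obtain
$1\lesssim4^{-n}r^2$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Lemma \ref{width}, part (1) is the case $w=1$ of Theorem A. In part (2) the
same lemma allows us to take $w=1+\lceil\epsilon n/\log n\rceil$. Choose
$\epsilon=1/(32C^2)$. For large $n$ we have $w\leq2\epsilon n/\log n$, so a
non-split $E$ has rank at least $2^{3n/4}\geq2^{\lfloor(n+1)/2\rfloor}$.
\end{proof}

\begin{proof}[Proof of Corollary C]
Let $R=S/(f)$ and let $I\subset R$ be the ideal of $Z$. A minimal set of $s$
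generators of $I$ gives an exact sequence
$$0\to M\to\bigoplus_{i=1}^sR(-e_i)\to R\to R/I\to0,\qquad 0<e_i\leq wd.$$
As $R/I$ is Cohen-Macaulay of codimension two, $M$ is a maximal Cohen-Macaulay
module. It defines an ACM bundle $E$ of rank $s-1$.

The ideal $I$ contains a regular sequence of two forms of degree $wd$. So $R/I$ is
a Cohen-Macaulay quotient, of the same dimension, of a complete intersection of
type $(d,wd,wd)$. Passing to Artinian reductions shows that its regularity is at
most $(2w+1)d-3$. Hence $M$ has regularity at most $(2w+1)d-1$ over $S$. It is
generated in positive degrees, so $\wid(E)\leq3wd$.

By Theorem A, $E$ is split and $M$ is free. By the Hilbert--Burch theorem, $I$ is
generated by the maximal minors of a homogeneous $s\times(s-1)$ matrix over $R$.
Lift this matrix to $S$, and let $Y\subset\bbP^{n+1}$ be defined by the maximal
minors of the lift. Then $X\cap Y=Z$. This forces $Y$ to have the expected
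codimension two, and so $Y$ is ACM.
\end{proof}

\end{document}
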